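# Width-Independent Linear Programming without Nonnegativity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a nearly linear-time algorithm that solves linear programs with coefficients of arbitrary sign to entrywise relative error. The algorithm returns either an exact certificate of infeasibility or an exact solution of a nearby program. In the nearby program, every coefficient is changed by a factor within $1\pm\epsilon$, and every right-hand side by a further additive $\delta$. With $N$ nonzeros and $n$ rows plus columns, the expected time is $\tilde O(N+\sqrt{Nn}/\epsilon)$. The magnitudes of the data and of the solution enter only through logarithms, as does $1/\delta$. To our knowledge, such *width-independent* guarantees were previously limited to positive programs and a few structured families, even for constant $\epsilon$. We obtain faster algorithms for linear separation, von Neumann's growth problem and fractional facility location. The analysis carries the Lyapunov argument of Reddi, Sra, Póczos and Smola for proximal SAGA over to a multiplicative method in which each constraint learns its own scale.

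## 1 Introduction

The subject of this paper is the linear feasibility problem

$$\text{find } x\in\mathbb R^d \quad\text{such that}\quad Ax\le b,\qquad x\ge0,\qquad \mathbf 1^\top x\le R, \tag{1}$$

where $A\in\mathbb R^{m\times d}$ and $b\in\mathbb R^m$ have entries in $[-U,U]$, and $U,R\ge1$. We write $n=m+d$ and $N=\operatorname{nnz}(A)+n$. An equality is a pair of rows, and a linear objective can be handled by bisection.

Interior-point methods solve (1) to high accuracy, but their general bounds are far from linear in $N$ on sparse instances [11]. First-order methods have cheap iterations, and variance reduction makes them cheaper still.

**Theorem (Informal).** [5]: *If (1) is feasible, a point that violates each row by at most $\epsilon UR$ can be found in time $\tilde O(N+\sqrt{Nn}/\epsilon)$.*

The factor $UR$ is the *width*. It measures how large a row can be anywhere in the domain, which can far exceed the size of that row at a solution. To resolve a row whose terms have size one, we must take $\epsilon<1/(UR)$, and the time grows linearly with the width.

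A more informative guarantee compares each violation with the terms of its own row:

$$Ax-b\le\epsilon\,(|A|x+|b|). \tag{2}$$

Absolute values are taken entrywise. This is the componentwise backward error of Oettli and Prager [20], and it is invariant under rescaling of rows and variables. Suppose that the coefficients within each row have one sign, so that the program is *positive* (mixed packing–covering). Then (2) is the familiar $(1+O(\epsilon))$-approximation, and a line of work begun by Luby and Nisan [19] removes the width.

**Theorem (Informal).** [28, 2, 26, 13]: *Positive programs can be approximated within $1+\epsilon$ in time $\tilde O(N/\epsilon^2)$. Pure packing and pure covering programs can be approximated in time $\tilde O(N/\epsilon)$.*

These results use the sign pattern in an essential way. In a packing or covering row, the right-hand side tells the algorithm the scale at which the row matters. A row as simple as $x_1\le x_2$ gives no such information: its tolerance depends on the unknown solution. With $m$ such rows there are $m$ unknown scales, and they depend on one another. Even the facility-location program, whose only mixed-sign rows are of this kind, has needed an algorithm of its own [28].

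This leaves a basic question: *does width independence require nonnegativity?* We show that it does not.

**Main Contributions**

Table 1 compares our guarantee with earlier ones.

- We solve (1) with arbitrary signs, to the accuracy (2) plus an additive $\delta$, in expected time $\tilde O(N+\sqrt{Nn}/\epsilon)$. The dependence on $U$, $R$ and $1/\delta$ is logarithmic. Thus the running time of [5] can be kept while its normwise error is replaced by an entrywise one. The additive term can be removed when some solution has a nonzero term in every row.

- We give a bounded, unbiased estimator of the *relative* residual of a row that reads two matrix entries. Its variance is controlled by a weighted Hellinger distance to a snapshot, however stale the snapshot is.

- We derive three applications. Linear separation is solved in time governed by a margin that is at least the usual margin under the best rescaling of the features. Von Neumann's growth factor is approximated in nearly linear time. Fractional facility location is approximated in time $\tilde O(N/\epsilon)$, improving the $\tilde O(N/\epsilon^2)$ bound of [28].

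| Method | Programs | Violation of row $i$ | Time, up to logarithms |
|---|---|---|---|
| [15] | arbitrary signs | $\epsilon UR$ | $n/\epsilon^2$ |
| [5] | arbitrary signs | $\epsilon UR$ | $N+\sqrt{Nn}/\epsilon$ |
| [23] | arbitrary signs, given a box $x\le\bar x$ | $\epsilon(\lvert A\rvert\bar x)_i$ | $N/\epsilon$ |
| [17] | pure packing or covering | relative | $N+n/\epsilon^2$ |
| [2, 26, 13] | pure packing or covering | relative | $N/\epsilon$ |
| [28] | positive | relative | $N/\epsilon^2$ |
| [8] | positive | relative | $N/\epsilon+m/\epsilon^2+d/\epsilon^3$ |
| **Theorem 2** | **arbitrary signs** | $\epsilon(\lvert A\rvert x+\lvert b\rvert)_i+\delta$ | $N+\sqrt{Nn}/\epsilon$ |

Table 1: First-order solvers for (1). In the last row, $x$ is the returned point.

### 1.1 Related Work

Our starting point is the analysis of Reddi, Sra, Póczos and Smola [22] for nonconvex proximal versions of SVRG [16] and SAGA [12]. They bound the variance by the squared distance to stored snapshots and place that distance in a Lyapunov function. Snapshot refreshes and a negative movement term then pay for the noise. We use this argument in a multiplicative geometry. Their paper does not consider the complexity of linear programming.

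The closest earlier algorithms are the following. Grigoriadis and Khachiyan [15] use skew-symmetry to control a sum of exponential weights. Koufogiannakis and Young [17] make their method width-independent for pure packing and covering, by sampling nonuniformly and charging work to the growth of the rows. Carmon, Jin, Sidford and Tian [5, 6] develop variance reduction for matrix games, including estimators that read single entries. We borrow all three ideas. Most recently, Diakonikolas and Kornowski [13] obtained a width-independent parallel algorithm for packing and covering with $1/\epsilon$ dependence.

Several smaller ingredients also have precedents. Pulling the iterate toward the snapshot appears in [5, 1], and the look-ahead point is a form of Popov's extrapolation [21]. Product-form weights and doubling of an unknown range appear in [7]. The symmetrization in our estimator is the one behind the acceptance ratios of Barker [3] and Bennett [4]. Rescaling methods such as Chubanov's [9] also double coordinate scales, but they aim at exact solutions and are not nearly linear.

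Finally, Kyng, Wang and Zhang [18] give evidence that a polynomial dependence on $1/\epsilon$ is unavoidable for nearly linear-time solvers, already for packing programs.

## 2 Preliminaries

Inequalities between vectors or matrices are entrywise. We count real arithmetic operations, comparisons, square roots and draws of uniform random numbers at unit cost. The notation $\tilde O$ hides factors polylogarithmic in $n,U,R,1/\epsilon$ and $1/\delta$. Throughout, $\epsilon,\delta\in(0,1/2]$.

**Definition 1.** *A vector $x\ge0$ is an $(\epsilon,\delta)$-solution of (1) if $\mathbf 1^\top x\le(1+\epsilon)R$ and*

$$Ax-b\le\epsilon(|A|x+|b|)+\delta\mathbf 1 .$$

*A certificate is a pair $y\ge0$, $y_0\ge0$ with $A^\top y+y_0\mathbf 1\ge0$ and $b^\top y+y_0R<0$.*

An $(\epsilon,\delta)$-solution satisfies exactly the system with matrix $A-\epsilon|A|$ and right-hand side $b+\epsilon|b|+\delta\mathbf 1$. A certificate proves that the unperturbed problem (1) is infeasible, since a feasible $x$ would give $0\le y^\top Ax+y_0\mathbf 1^\top x<0$.

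As in [14, 15], we treat the primal and dual together through a skew-symmetric matrix.

**Definition 2.** *Let $M=-M^\top$ have entries in $[-1,1]$. A vector $w\ge0$ with $\|w\|_1=1$ is an $(\epsilon,\delta)$-equilibrium of $M$ if*

$$Mw\le\epsilon|M|w+\delta\mathbf 1 .$$

When we discuss such a matrix, $n$ is its order and $N$ its number of nonzeros. If row $i$ vanishes, the unit vector $e_i$ is an equilibrium. We therefore assume that no row vanishes, so that $N\ge n\ge2$. We write $\sigma_{ij}$ for the sign of $M_{ij}$.

## 3 Algorithms

We first compute equilibria, and then reduce (1) to that task.

### 3.1 Skew-Symmetric Systems

Algorithm 1, which we call RelSaga, keeps three positive numbers for each index $i$: an iterate $u_i$, a snapshot $\tilde u_i$ and a scale $s_i$. As in SAGA, snapshots are refreshed one at a time. The state determines

$$\rho_i=\frac{(M\tilde u)_i}{(|M|\tilde u)_i},\qquad v_i=(1+4\eta\rho_i)\,u_i,\qquad \ell_i=(|M|v)_i,\qquad Z=\sum_i\frac{\ell_i}{s_i}. \tag{3}$$

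Here $\eta$ is the step size, $\rho_i\in[-1,1]$ is the relative residual at the snapshot, and $v$ is a look-ahead point. We call $\ell_i$ the *load* of row $i$. The individual loads are never computed.

An iteration draws row $i$ with probability $\ell_i/(s_iZ)$, together with two entries of that row. The entry $j$ is drawn according to the look-ahead point and the entry $k$ according to the snapshot. The relative residual $(Mv)_i/\ell_i$ is then estimated by

$$g=\rho_i+\xi,\qquad \xi=(\sigma_{ij}-\sigma_{ik})\,\frac{v_j\tilde u_k-v_k\tilde u_j}{v_j\tilde u_k+v_k\tilde u_j}. \tag{4}$$

We always have $|g|\le3$, and $\xi=0$ when $v$ is proportional to $\tilde u$. The estimate is unbiased even though the denominator $\ell_i$ is unknown (Lemma 1).

---
**Algorithm 1:** RelSaga$(M,\eta,p,K,S)$

1. Set $u=\tilde u=s=\mathbf 1$ and $w=0$. Repeat Steps 2–6.
2. With $\rho,v,Z$ as in (3), set $w\leftarrow w+v/Z$.
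3. Draw $(i,j)$ with probability $|M_{ij}|v_j/(s_iZ)$. Then draw $k$ with probability $|M_{ik}|\tilde u_k/(|M|\tilde u)_i$.
4. With probability $p$, *refresh*: replace both $u_i$ and $\tilde u_i$ by $\sqrt{u_i\tilde u_i}$. Otherwise, *step*: set $u_i\leftarrow u_i/(1-\eta g)$, with $g$ as in (4).
5. If row $i$ has now been drawn $SK$ times, **output** $\bar w=w/\|w\|_1$ and stop.
6. If the number of draws of row $i$ is a multiple of $K$, *restart*: double $s_i$, and then set $u_i=\tilde u_i=1/s_i$.
---

**Theorem 1.** *Let $S=\lceil\log_2(1/\delta)\rceil$ and $L=\ln(12nS)$. Run Algorithm 1 with*

$$\eta=\tfrac1{24}\sqrt{n/N},\qquad p=64\eta^2,\qquad K=\lceil16L/(\eta\epsilon)\rceil .$$

*The output is an $(\epsilon,\delta)$-equilibrium of $M$ with probability at least $3/4$. The expected time is*

$$O\Big(\big(N+\sqrt{Nn}\,L/\epsilon\big)\,S\log n\Big).$$

The output can be checked in time $O(N)$. Repeating until the check passes gives an algorithm that is always correct and has the same expected time, up to a constant.

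### 3.2 General Linear Programs

We apply Theorem 1 to the skew-symmetric embedding of a slightly relaxed copy of (1). The relaxation turns an approximate dual solution into an exact certificate. This gives our main result.

**Theorem 2.** *Let $\Lambda=\ln\big(UR/(\epsilon\delta)\big)$. There is a randomized algorithm that always returns either an $(\epsilon,\delta)$-solution of (1) or a certificate, in expected time*

$$O\Big(\Big(N+\frac{\sqrt{Nn}\,\log(n\Lambda)}{\epsilon}\Big)\Lambda\log n\Big)=\tilde O\Big(N+\frac{\sqrt{Nn}}{\epsilon}\Big).$$

The bound is at most $\tilde O(\min\{N/\epsilon,\ N+n/\epsilon^2\})$. The additive error matters only for rows in which all the terms are nearly zero.

**Corollary 1.** *Suppose that (1) has a solution $x^*$ with $|A|x^*+|b|\ge\mu\mathbf 1$, for a given $\mu\in(0,1]$. Then a vector $x\ge0$ satisfying (2) can be found within the time bound of Theorem 2 for $\delta=\epsilon\mu$.*

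**Corollary 2.** *Suppose that (1) is feasible. Let $c\in[-U,U]^d$, and let $\mathrm{OPT}$ be the minimum of $c^\top x$ subject to (1). In expected time $\tilde O(N+\sqrt{Nn}/\epsilon)$, one can find an $(\epsilon,\delta)$-solution $x$ with*

$$c^\top x\le\mathrm{OPT}+\epsilon\big(|c|^\top x+|\mathrm{OPT}|\big)+3\delta .$$

**Discussion**: Each row runs through epochs of $K$ draws on its own clock. During an epoch at scale $s_i$, the row accumulates residual $O(s_iL/\eta)$. If the epoch is completed, the row also accumulates load $\Omega(s_iK)$. The scale cancels in the ratio, which is why the error is relative. A heavily loaded row doubles its scale and is then drawn less often per unit of load, which is why the width enters only through a logarithm.

It matters that rows are drawn according to their load at $v$ alone. Sampling according to $v+\tilde u$ would let a stale snapshot advance the clock of a row without adding load to the output. The estimator (4) avoids this.

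## 4 General Convergence Analysis

Theorem 1 is one setting of the parameters in the following result.

**Theorem 3.** *Let $0<\eta\le1/24$ and $64\eta^2\le p\le1/9$. Let $S\ge1$ and $K\ge6L$ be integers, where $L=\ln(12nS)$. With probability at least $3/4$, the output of Algorithm 1 satisfies*

$$M\bar w\le\frac{16L}{\eta K}\Big(|M|\bar w+2^{-S}\mathbf 1\Big).$$

*The expected time is $O\big((N+nK+pKN)\,S\log n\big)$.*

The proof rests on the Lyapunov function

$$\Phi=\sum_is_i(u_i+\tilde u_i)=2\sum_is_i\sqrt{u_i\tilde u_i}+\sum_is_i\big(\sqrt{u_i}-\sqrt{\tilde u_i}\big)^2 . \tag{5}$$

As in [22], it is a potential plus a squared distance to the snapshots. A refresh preserves the first sum and deletes one term of the second. The first-order effect of a step vanishes in expectation because $M$ is skew-symmetric. The variance that index $j$ causes in other rows is proportional to its own load $\ell_j$, because $|M|$ is symmetric. Its refresh rate is also proportional to $\ell_j$. Hence each index pays for its own noise once $p\ge64\eta^2$, whatever the scales are.

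For accuracy $\epsilon$ and $p=64\eta^2$, the steps cost $\tilde O(n/(\eta\epsilon))$ and the refreshes cost $\tilde O(\eta N/\epsilon)$. Theorem 1 balances these two terms.

## 5 Extensions

For the following problems, small backward error gives a guarantee for the unperturbed instance.

**Linear separation.** Given $A\in[-1,1]^{m\times d}$, we seek $x\in\mathbb R^d$, of any signs, with $Ax>0$.

**Theorem 4.** *Let $\gamma\in(0,1]$ and $R\ge1$ be given. Suppose that some $x^*$ satisfies*

$$Ax^*\ge\gamma|A||x^*|,\qquad Ax^*\ge\mathbf 1,\qquad\|x^*\|_1\le R .$$

*Then a vector $x$ with $Ax>0$ can be found in expected time $(N+\sqrt{Nn}/\gamma)\operatorname{polylog}(nR/\gamma)$.*

The methods of [5] achieve this form of bound with the $\ell_1$ or Euclidean margin in place of $\gamma$. For every positive diagonal matrix $D$ and all conjugate exponents $q,q'$, Hölder's inequality gives

$$\frac{(Ax^*)_i}{(|A||x^*|)_i}\ \ge\ \frac{(Ax^*)_i}{\|A_iD\|_{q'}\,\|D^{-1}x^*\|_q},$$

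where $A_i$ is row $i$. So $\gamma$ can be taken at least as large as the normalized margin of $x^*$ under the best $\ell_q$ norm and the best feature scaling. The algorithm needs to know neither.

**Von Neumann's growth problem.** Let $A,B\ge0$ be $m\times d$ input and output matrices, where every column of $A$ is nonzero. The growth factor [24] is

$$\alpha^*=\max\{\alpha:\ Bx\ge\alpha Ax\text{ for some }x\ge0,\ x\ne0\}.$$

It generalizes the Perron eigenvalue to rectangular pairs and can be computed by interior-point methods [27]. We know of no earlier width-independent nearly linear-time algorithm for it. Here $N$ also counts the nonzeros of $B$.

**Theorem 5.** *Suppose that the nonzero entries of $A$ and $B$ lie in $[1/U,1]$, and that some optimal $x^*$ satisfies $Bx^*\ge\mathbf 1$ and $\|x^*\|_1\le R$, for a given $R$. Then a nonzero $x\ge0$ with $Bx\ge(1-\epsilon)\alpha^*Ax$ can be found in expected time $\tilde O(N+\sqrt{Nn}/\epsilon)$.*

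**Facility location.** There are $N$ eligible client–facility pairs $(i,j)$, with at least one for each client. Opening costs $f_j$ and assignment costs $c_{ij}$ are nonnegative and need not be metric. The fractional problem is

$$\min\ \sum_jf_jy_j+\sum_{i,j}c_{ij}x_{ij}\qquad\text{subject to}\qquad\sum_jx_{ij}\ge1,\quad0\le x_{ij}\le y_j . \tag{6}$$

**Theorem 6.** *A feasible solution of (6) with cost at most $1+\epsilon$ times the optimum can be found in expected time $O\big(N\epsilon^{-1}\log^4(N/\epsilon)\big)$.*

Young's algorithm [28] takes time $\tilde O(N/\epsilon^2)$. The earlier method of Chudak and Eleutério [10] has $1/\epsilon$ dependence but is superlinear in $N$.

## 6 Final Discussion

When error is measured entry by entry, width independence does not depend on the sign pattern of the constraints. Every program of the form (1) admits a nearly linear-time approximation scheme in this sense, at the variance-reduced rate known for matrix games.

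Our bounds count arithmetic operations, and we have not analyzed rounding errors. The variables in (1) are nonnegative, so splitting a free variable gives a guarantee in terms of $|A|(x^++x^-)$ rather than $|A||x|$. The algorithm is also sequential. We leave open whether the guarantee of Theorem 2 can be reached in parallel depth $\operatorname{poly}(\log n,\Lambda,1/\epsilon)$.

## A Convergence Analysis for RelSaga

The lemmas used here are collected in Appendix D.

### A.1 General Convergence Analysis: Proof of Theorem 3

*Proof.* The time bound is Lemma 2. Each row is drawn at most $SK$ times, so there are at most $nSK$ iterations. Since $|\eta g|\le1/8$ and $|4\eta\rho_i|\le1/6$, the vectors $u,\tilde u,v$ stay positive, and $u\le2v$.

**One iteration.** Condition on the history before an iteration. Let $\Phi^+$ be the value of (5) after Step 4, and put $D_i=(\sqrt{u_i}-\sqrt{\tilde u_i})^2$. A refresh of $i$ changes $\Phi$ by $-s_iD_i$.

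For a step at $i$, use $1/(1-z)\le1+z+2z^2$, which holds for $z\le1/2$. The change in $u_i$ is at most

$$u_i(\eta g+2\eta^2g^2)=\eta v_ig+\eta^2u_i(2g^2-4\rho_ig)=\eta v_ig+2\eta^2u_i(\xi^2-\rho_i^2).$$

The first equality is the definition of $v_i$, and the second uses $g=\rho_i+\xi$.

Row $i$ is drawn with probability $\ell_i/(s_iZ)$, and Lemma 1 gives $\ell_i\,\mathbb E[g\mid i]=(Mv)_i$. Therefore

$$Z\,\mathbb E[\Phi^+-\Phi]\le(1-p)\Big[\eta\,v^\top Mv+\underbrace{2\eta^2\sum_iu_i\ell_i\,\mathbb E[\xi^2\mid i]}_{T_1}-2\eta^2\sum_i\ell_iu_i\rho_i^2\Big]-p\sum_i\ell_iD_i . \tag{7}$$

Skew-symmetry gives $v^\top Mv=0$. To bound $T_1$, put $h_j=(\sqrt{v_j}-\sqrt{\tilde u_j})^2$. Then

$$T_1\le32\eta^2\sum_{i,j}v_i|M_{ij}|h_j=32\eta^2\sum_j\ell_jh_j .$$

The inequality uses Lemma 1 and $u\le2v$. The equality uses $|M_{ij}|=|M_{ji}|$. Since $|\sqrt{1+z}-1|\le|z|$ for $z\ge-1$, we also have

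$$h_j\le2D_j+2(\sqrt{v_j}-\sqrt{u_j})^2\le2D_j+32\eta^2u_j\rho_j^2 .$$

Substituting these bounds in (7) yields

$$Z\,\mathbb E[\Phi^+-\Phi]\le(64\eta^2-p)\sum_i\ell_iD_i+(1-p)\,\eta^2(1024\eta^2-2)\sum_i\ell_iu_i\rho_i^2\le0, \tag{8}$$

because $p\ge64\eta^2$ and $\eta\le1/24$.

**Restarts.** Define

$$\Psi=\Phi+2\sum_i(S-1-\log_2s_i).$$

We always have $s_i\le2^{S-1}$, so $\Psi\ge\Phi>0$. Initially $\Psi=2nS$. A restart replaces the positive term $s_i(u_i+\tilde u_i)$ by $2$ and lowers the second part of $\Psi$ by $2$. It therefore does not increase $\Psi$.

By (8), the values of $\Psi$ after Step 4 of successive iterations form a nonnegative supermartingale. Lemma 3 shows that, with probability at least $11/12$, they never exceed $24nS=2e^L$. On this event, the AM–GM inequality gives

$$s_i^2u_i\tilde u_i\le(\Phi/2)^2\le e^{2L}\qquad\text{for all } i, \text{ after every Step 4.} \tag{9}$$

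**One epoch.** Fix a row $i$ and $r\in\{0,\dots,S-1\}$. Let $\mathcal T$ be the set of iterations that begin with $s_i=2^r$. We call $\mathcal T$ epoch $r$ of row $i$, and we call it *complete* if it contains $K$ draws of row $i$. Whether iteration $t$ belongs to $\mathcal T$ is determined by the history before $t$. Using superscripts for iterations, put

$$w^{i,r}=\sum_{t\in\mathcal T}\frac{v^t}{Z^t}.$$

We first bound the residual. Let $\chi^t$ indicate that iteration $t$ draws row $i$ and takes a step. By Lemma 1, for $t\in\mathcal T$ the conditional mean of $\eta g^t\chi^t$ is

$$\mu^t=\frac{(1-p)\,\eta\,(Mv^t)_i}{2^rZ^t}.$$

Consider

$$Y=\prod_{t\in\mathcal T}(1-\eta g^t\chi^t)\,e^{\mu^t}.$$

Each factor is positive and has conditional mean $(1-\mu^t)e^{\mu^t}\le1$. Hence $\mathbb E Y\le1$, and $Y\le e^L$ except with probability $e^{-L}$.

The product $s_i^2u_i\tilde u_i$ equals $1$ at the start of the epoch. A refresh preserves it, and a step at $i$ divides it by $1-\eta g$. So its value after the last Step 4 of the epoch is $\prod_{t\in\mathcal T}(1-\eta g^t\chi^t)^{-1}$. If (9) holds and $Y\le e^L$, it follows that $\sum_{t\in\mathcal T}\mu^t\le3L$. Since $p\le1/9$, we obtain

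$$(Mw^{i,r})_i\le\frac{4L}{\eta}\,2^r . \tag{10}$$

This also holds trivially when $\mathcal T$ is empty.

We next bound the load. Let $\psi^t$ indicate that iteration $t$ draws row $i$. For $t\in\mathcal T$, its conditional mean is $q^t=\ell_i^t/(2^rZ^t)$. Each factor of

$$Y'=\prod_{t\in\mathcal T}2^{\psi^t}e^{-q^t}$$

has conditional mean $(1+q^t)e^{-q^t}\le1$. Hence $Y'\le e^L$ except with probability $e^{-L}$. For a complete epoch this gives $\sum_{t\in\mathcal T}q^t\ge K\ln2-L\ge K/2$, that is,

$$(|M|w^{i,r})_i\ge\frac K2\,2^r . \tag{11}$$

There are $nS$ pairs $(i,r)$. By a union bound, (10) holds for all epochs and (11) for all complete epochs, except with probability at most $1/12+2nSe^{-L}=1/4$.

**Summing over epochs.** Suppose that row $i$ has completed $r_i$ epochs when the algorithm stops. Its epochs partition the iterations, and only those with $r\le r_i$ can be nonempty. Summing (10) and (11) gives

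$$(Mw)_i\le\frac{4L}{\eta}\big(2(2^{r_i}-1)+1\big),\qquad(|M|w)_i\ge\frac K2\,(2^{r_i}-1).$$

Consequently,

$$(Mw)_i\le\frac{16L}{\eta K}\,(|M|w)_i+\frac{4L}{\eta}. \tag{12}$$

The row $i^*$ that triggers Step 5 has completed $S$ epochs. Since the entries of $M$ lie in $[-1,1]$,

$$\|w\|_1\ge(|M|w)_{i^*}\ge\frac K2(2^S-1)\ge\frac K4\,2^S .$$

Dividing (12) by $\|w\|_1$ proves the theorem. ∎

### A.2 Proof of Theorem 1

*Proof.* Since $N\ge n$, we have $\eta\le1/24$ and $p\le1/9$. Also $K\ge6L$, so Theorem 3 applies. Its guarantee is the required one, because $16L/(\eta K)\le\epsilon$ and $2^{-S}\le\delta$. For the time bound,

$$nK+pKN=O\Big(\frac L\epsilon\Big(\frac n\eta+\eta N\Big)\Big)=O\Big(\frac{L\sqrt{Nn}}\epsilon\Big). \qquad ∎$$

## B Analysis for General Linear Programs

### B.1 Proof of Theorem 2

*Proof.* Put $\theta=\epsilon/16$, $\beta=\epsilon\delta/8$ and $\nu=\beta/(8R)$. Note that $\theta,\beta\le\epsilon/16\le1/32$. Define the $(m+1)\times(d+1)$ matrices

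$$G=\begin{pmatrix}A&-b\\ \mathbf 1^\top&-R\end{pmatrix},\qquad E=\mathbf 1e_{d+1}^\top,\qquad H=G-2\theta|G|-2\beta E .$$

Then $|H|\le2|G|+2\beta E$, and the entries of $H$ are at most $3UR$ in absolute value. The skew-symmetric matrix

$$M=\frac1{3UR}\begin{pmatrix}0&H\\-H^\top&0\end{pmatrix}$$

has order $n+2$ and $O(N)$ nonzeros. Use Theorem 1, repeated until the check passes, to find a $(\theta,\nu/(3UR))$-equilibrium $(y,z)$. Here $S=O(\Lambda)$, which gives the stated time.

The equilibrium conditions read

$$Hz\le\theta|H|z+\nu\mathbf 1,\qquad-H^\top y\le\theta|H|^\top y+\nu\mathbf 1 .$$

Write $z=(\bar x,\tau)$ and $y=(\bar y,y_0)$, where $\tau$ and $y_0$ are scalars. Substituting the definition of $H$ and the bound on $|H|$, we get

$$Gz\le4\theta|G|z+(3\beta\tau+\nu)\mathbf 1, \tag{13}$$

$$G^\top y\ge\beta\|y\|_1e_{d+1}-\nu\mathbf 1. \tag{14}$$

Since $\|y\|_1+\|z\|_1=1$, one of the following two cases occurs.

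*Case 1: $\|y\|_1\ge1/2$.* The first $d$ coordinates of (14) give $A^\top\bar y+(y_0+\nu)\mathbf 1\ge0$. The last coordinate gives

$$b^\top\bar y+(y_0+\nu)R\le(R+1)\nu-\beta/2\le-\beta/4<0 .$$

So $(\bar y,y_0+\nu)$ is a certificate.

*Case 2: $\|z\|_1\ge1/2$.* The last row of (13) is

$$(1-4\theta)\,\mathbf 1^\top\bar x\le(1+4\theta)R\tau+3\beta\tau+\nu . \tag{15}$$

It implies $\mathbf 1^\top\bar x\le2R\tau+1/8$. Hence $1/2\le\|z\|_1\le3R\tau+1/8$, so that $\tau\ge1/(8R)$ and $\nu\le\beta\tau$.

Put $x=\bar x/\tau$. The first $m$ rows of (13) give

$$Ax-b\le\tfrac\epsilon4(|A|x+|b|)+4\beta\mathbf 1,$$

and $4\beta\le\delta$. Finally, (15) gives $(1-\epsilon/4)\mathbf 1^\top x\le(1+\epsilon/2)R$, which implies $\mathbf 1^\top x\le(1+\epsilon)R$. Thus $x$ is an $(\epsilon,\delta)$-solution. ∎

### B.2 Proof of Corollary 1

*Proof.* Add the rows $-|A|x\le|b|-\mu\mathbf 1$. The enlarged system is satisfied by $x^*$, so Theorem 2 returns an $(\epsilon/2,\epsilon\mu/4)$-solution $x$. The new rows give

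$$(1+\epsilon/2)(|A|x+|b|)\ge(1-3\epsilon/4)\,\mu\mathbf 1,$$

and hence $|A|x+|b|\ge(\mu/2)\mathbf 1$. In each original row, the additive error $\epsilon\mu/4$ is therefore at most $\frac\epsilon2(|A|x+|b|)_i$. This proves (2). ∎

### B.3 Proof of Corollary 2

*Proof.* Call $\lambda$ *accepted* if Theorem 2, applied with the extra row $c^\top x\le\lambda$, returns a solution. Every $\lambda\ge\mathrm{OPT}$ is accepted.

Bisect the interval $[-UR-1,\,UR]$, keeping a lower end below $\mathrm{OPT}$ and an accepted upper end. After $O(\Lambda)$ calls we have an accepted $\lambda\le\mathrm{OPT}+\delta$. Its solution satisfies

$$c^\top x\le\lambda+\epsilon|\lambda|+\epsilon|c|^\top x+\delta .$$

The map $\lambda\mapsto\lambda+\epsilon|\lambda|$ is increasing and $2$-Lipschitz, and the claim follows. ∎

## C Analysis of the Extensions

### C.1 Proof of Theorem 4

*Proof.* Let $\bar A=[A,\,-A]$, and consider the system

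$$\big(\bar A-\tfrac\gamma2|\bar A|\big)z\ge\tfrac12\mathbf 1,\qquad z\ge0,\qquad\mathbf 1^\top z\le R .$$

The positive and negative parts of $x^*$ form a solution, since $Ax^*-\frac\gamma2|A||x^*|\ge\frac12Ax^*$. So Theorem 2 returns a $(\gamma/4,1/8)$-solution $z=(z^+,z^-)$. It satisfies

$$\bar Az-\tfrac\gamma2|\bar A|z\ge\tfrac12\mathbf 1-\tfrac\gamma4\big(\tfrac32|\bar A|z+\tfrac12\mathbf 1\big)-\tfrac18\mathbf 1 .$$

Therefore $A(z^+-z^-)=\bar Az\ge\frac14\mathbf 1$. ∎

### C.2 Proof of Theorem 5

*Proof.* Since $Ax^*\le R\mathbf 1\le R\,Bx^*$, we have $\alpha^*\ge1/R$. Summing the rows of $Bx^*\ge\alpha^*Ax^*$ gives $\alpha^*\le mU$.

For a trial value $\alpha$, apply Theorem 2 to

$$(\alpha A-B)x\le0,\qquad-Bx\le-\mathbf 1,$$

with both accuracy parameters equal to $\theta=\epsilon/8$. A solution is returned whenever $\alpha\le\alpha^*$.

Any returned $x$ satisfies $(1+\theta)Bx\ge(1-2\theta)\mathbf 1$, so $Bx\ge\frac12\mathbf 1$ and $x\ne0$. Using $|\alpha A-B|\le\alpha A+B$, it also satisfies

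$$(1-\theta)\alpha Ax\le(1+\theta)Bx+\theta\mathbf 1\le(1+3\theta)Bx .$$

Thus $Bx\ge(1-\epsilon/2)\alpha Ax$.

Run binary search over the values $(1+\epsilon/2)^k/R$, $k\ge0$, up to the first one that exceeds $mU$. With logarithmically many calls, it finds an accepted $\alpha\ge\alpha^*/(1+\epsilon/2)$. The corresponding $x$ satisfies $Bx\ge(1-\epsilon)\alpha^*Ax$. ∎

### C.3 Proof of Theorem 6

*Proof.* We first bound the numbers in the instance. For each client $i$, let $j(i)$ minimize $f_j+c_{ij}$. If all these minima are zero, the assignment $i\mapsto j(i)$ is optimal. Otherwise, scale the costs so that the largest minimum is $1$. Then $1\le\mathrm{OPT}\le N$.

Any amount of the demand of client $i$ can be moved to $j(i)$ at cost at most $1$ per unit, opening cost included. So we may delete all pairs with $c_{ij}>1$. We may also delete every facility with $f_j>N$, because moving all its clients costs at most $Ny_j$. Finally, delete facilities with no eligible client. These deletions leave $\mathrm{OPT}$ unchanged. At most $2N$ variables remain, and some optimal solution has all of them in $[0,1]$.

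Put $\theta=\epsilon/40$, $\delta=\theta/N^2$ and $\kappa=(1+\theta)/(1-2\theta)$. Then $1+2\theta\le\kappa\le1+\epsilon/10$. For a trial value $\lambda\in[1,2N]$, apply Theorem 2 to the constraints of (6) and the row $\mathrm{cost}(x,y)\le\lambda$. Use accuracy $(\theta,\delta)$ and $U=R=2N$. The system has $O(N)$ rows, columns and nonzeros, so one call takes expected time $O(N\epsilon^{-1}\log^3(N/\epsilon))$.

A solution is returned whenever $\lambda\ge\mathrm{OPT}$, and any returned solution satisfies

$$\sum_jx_{ij}\ge\frac1\kappa,\qquad x_{ij}\le\kappa(y_j+\delta),\qquad\mathrm{cost}(x,y)\le\kappa(\lambda+\delta).$$

Hence $(\kappa x,\ \kappa^2(y+\delta\mathbf 1))$ is feasible for (6). Since $\sum_jf_j\le N^2$, its cost is at most

$$\kappa^2\big(\kappa(\lambda+\delta)+\theta\big)\le\kappa^3(\lambda+2\theta)\le\kappa^4\lambda .$$

Binary search over the powers of $\kappa$ in $[1,2N]$ finds an accepted $\lambda\le\kappa\,\mathrm{OPT}$ with $O(\log(N/\epsilon))$ calls. The result follows from $\kappa^5\le1+\epsilon$. ∎

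## D Lemmas

The first lemma plays the role that the SAGA variance bound plays in [22].

**Lemma 1.** *Condition on the history before an iteration and on the drawn row $i$. The estimator (4) satisfies*

$$\ell_i\,\mathbb E[g\mid i]=(Mv)_i,\qquad\ell_i\,\mathbb E[\xi^2\mid i]\le8\sum_j|M_{ij}|\big(\sqrt{v_j}-\sqrt{\tilde u_j}\big)^2 .$$

*Proof.* Write $a_j=|M_{ij}|$ and $\tilde\ell_i=\sum_ja_j\tilde u_j$. Given $i$, the pair $(j,k)$ has probability $a_ja_kv_j\tilde u_k/(\ell_i\tilde\ell_i)$.

Both factors of $\xi=\xi_{jk}$ change sign when $j$ and $k$ are exchanged, so $\xi_{jk}=\xi_{kj}$. Therefore, for any function $\phi$,

$$\mathbb E[\phi(\xi)\mid i]=\frac1{2\ell_i\tilde\ell_i}\sum_{j,k}a_ja_k\,(v_j\tilde u_k+v_k\tilde u_j)\,\phi(\xi_{jk}). \tag{16}$$

For $\phi(\xi)=\xi$, the denominator in (4) cancels, and

$$\mathbb E[\xi\mid i]=\frac1{\ell_i\tilde\ell_i}\sum_{j,k}a_ja_k(\sigma_{ij}-\sigma_{ik})\,v_j\tilde u_k=\frac{(Mv)_i}{\ell_i}-\rho_i .$$

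This proves the first claim.

For the second claim, take $\phi(\xi)=\xi^2$ in (16). We use $(\sigma_{ij}-\sigma_{ik})^2\le4$, and $(x-y)^2/(x+y)\le2(\sqrt x-\sqrt y)^2$ for $x,y>0$. With $Q=\sum_ja_j\sqrt{v_j\tilde u_j}$, we obtain

$$\ell_i\,\mathbb E[\xi^2\mid i]\le\frac4{\tilde\ell_i}\sum_{j,k}a_ja_k\Big(\sqrt{v_j\tilde u_k}-\sqrt{v_k\tilde u_j}\Big)^2=8\Big(\ell_i-\frac{Q^2}{\tilde\ell_i}\Big)\le8(\ell_i-2Q+\tilde\ell_i).$$

The last inequality is $(Q-\tilde\ell_i)^2\ge0$. The final expression equals $8\sum_ja_j(\sqrt{v_j}-\sqrt{\tilde u_j})^2$. ∎

**Lemma 2.** *Algorithm 1 can be implemented in expected time $O\big((N+nK+pKN)\,S\log n\big)$.*

*Proof.* A binary tree of partial sums over at most $n$ weights can be built in linear time. In time $O(\log n)$, it can change a weight or draw an item with probability proportional to its weight. We maintain the following:

1. For each $j$, a tree over the nonzero weights $|M_{ij}|/s_i$. Call their total $\omega_j$.
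2. One tree over the weights $v_j\omega_j$. Their total is $Z$.
3. For each $i$, a tree over the nonzero weights $|M_{ik}|\tilde u_k$, together with the number $(M\tilde u)_i$. These determine $\rho_i$.

Initialization takes time $O(N)$. In Step 3, we draw $j$ from the second structure, then $i$ from the first, and then $k$ from the third. This gives the required distribution in time $O(\log n)$.

The vector $w$ is updated lazily. We keep the running sum of $1/Z$. Just before $v_j$ changes, and once at the end, we add to $w_j$ the product of $v_j$ and the increase of this sum since the previous update of $w_j$.

A step at $i$ changes only $u_i$ and $v_i$, and costs $O(\log n)$. Let $N_i$ be the number of nonzeros in row $i$, which is also the number in column $i$. A refresh or restart of $i$ affects only $i$ and the $N_i$ indices $j$ with $M_{ij}\ne0$. For each of them it changes $O(1)$ tree weights and stored numbers, so it costs $O(N_i\log n)$.

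Row $i$ is drawn at most $SK$ times and restarted fewer than $S$ times. Each draw causes a refresh with probability $p$, so the expected number of its refreshes is at most $pSK$. Summing over $i$ gives the bound. ∎

The last lemma is Ville's maximal inequality.

**Lemma 3** ([25]). *If $(X_t)$ is a nonnegative supermartingale and $a>0$, then $\Pr[\sup_tX_t\ge a]\le\mathbb E[X_0]/a$.*
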